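\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\Rc}{\operatorname{Rc}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\gt}{\tilde{g}}
\newcommand{\Xt}{\tilde{X}}
\newcommand{\delt}{\widetilde{\nabla}}
\newcommand{\Rmt}{\widetilde{\Rm}}
\newcommand{\Rct}{\widetilde{\Rc}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Ct}{\widetilde{\mathcal{C}}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\Reg}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}

\title[Rigidity of shrinking solitons from a piece of the cone]{Rigidity of shrinking gradient Ricci solitons from a piece of the asymptotic cone}
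\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Cc$ be the product of $\RR^k$, $k\geq 0$, with the cone over a closed real-analytic manifold. We show that if two complete gradient shrinking Ricci solitons of bounded curvature each contain an open piece of $\Cc$ in a blow-down, then their universal covers are isometric. The pieces may be arbitrarily small and need not be the same. We also show that a shrinker is determined near infinity by its asymptotics to infinite order along any end of bounded curvature whose Ricci tensor approaches, at a polynomial rate, that of the product of a flat and an Einstein manifold. This contains both the conical and the cylindrical uniqueness theorems of Kotschwar and Wang.
\end{abstract}
\maketitle

\section{Introduction}

A \emph{gradient shrinking Ricci soliton}, or \emph{shrinker}, is a connected Riemannian manifold $(M,g)$ with a smooth function $f$ such that
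\begin{equation}\label{eq:shrinker}
 \Rc+\nabla\nabla f=\frac g2,\qquad R+|\nabla f|^2=f .
\end{equation}
We assume completeness only when we say so. If $\Xi_s$ is the flow of $X=\nabla f$, the metrics
\begin{equation}\label{eq:flow}
 g(t)=-t\,\Xi_{-\log(-t)}^*g
\end{equation}
solve the Ricci flow wherever they are defined, and they are defined on $M\times(-\infty,0)$ when $g$ is complete \cite{Zhang}. These solutions model the Type I singularities of the flow \cite{EMT}. The geometry of $g$ at spatial infinity is what remains of $g(t)$ at the singular time, and it is natural to ask how much of it one must know in order to recover $g$.

Kotschwar and Wang gave two answers. In \cite{KWcone} they proved that two shrinkers asymptotic to the same regular cone along an end of each are isometric near infinity on those ends. In \cite{KWcyl} they proved that a shrinker which agrees to infinite order along an end with a round cylinder is isometric to the cylinder there. We show that much less than the whole cone is needed in the first result, and that the two results are cases of one theorem.

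\subsection{Shrinkers with a prescribed piece of a cone}

For a closed connected Riemannian manifold $\Sigma$, the \emph{regular cone} $C(\Sigma)$ is $(0,\infty)\times\Sigma$ with the metric $dr^2+r^2g_\Sigma$. An \emph{end} is an unbounded component of the complement of a compact set. As in \cite{KWcone}, $M$ is \emph{asymptotic to $C(\Sigma)$ along an end} if the end can be identified with $(a,\infty)\times\Sigma$ so that the blow-downs of $g$ by the dilations of the cone converge to the cone metric in $C^2_{\mathrm{loc}}$. We will use a weaker notion. Fix $k\geq0$ and let
\[
 \Cc=\RR^k\times C(\Sigma),\qquad g_c=|dy|^2+dr^2+r^2g_\Sigma,\qquad \dim\Cc=n,\quad \dim\Sigma\geq1 .
\]

\begin{definition}\label{def:piece}
A complete $n$-manifold $(M,g)$ \emph{contains a piece of $\Cc$ at infinity} if there are an open set $U\subset\Cc$, points $x_0\in U$ and $p\in M$, numbers $\lambda_j\to\infty$, and embeddings $\Phi_j:U\to M$, such that $\lambda_j^{-2}\Phi_j^*g\to g_c$ uniformly on $U$ and $\lambda_j^{-1}d(p,\Phi_j(x_0))$ is bounded.
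\end{definition}

The convergence here is only $C^0$, along one sequence of scales, on a set as small as we please. Nothing is said about the rest of the blow-down, which could a priori be singular or collapsed.

\begin{theorem}\label{thm:cone}
Suppose that $\Sigma$ is real-analytic, and let $M_1$ and $M_2$ be $n$-dimensional shrinkers, each of which satisfies one of the following conditions.
\begin{enumerate}
\item[(a)] It is complete, has bounded curvature, and contains a piece of $\Cc$ at infinity.
\item[(b)] It is the product of the Gaussian shrinker $\RR^k$ with a shrinker that is asymptotic along an end to a regular cone $C(\Sigma')$, where some nonempty open subset of $\Sigma'$ is isometric to an open subset of $\Sigma$.
\end{enumerate}
Let $\widetilde\Sigma$ be the universal cover of $\Sigma$. Then, for some $a$, there is a metric on $\RR^k\times(a,\infty)\times\widetilde\Sigma$ which admits local isometries into both $M_1$ and $M_2$. If $M_1$ and $M_2$ are complete, their universal covers are isometric.
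\end{theorem}

The cross-section of a regular cone to which a shrinker is asymptotic is always real-analytic \cite[Corollary 3.2]{KWisom}. So the following is a special case.

\begin{corollary}\label{cor:cone}
Let $M$ be a complete shrinker asymptotic to $C(\Sigma)$ along some end. Every complete shrinker of bounded curvature which contains a piece of $\RR^k\times C(\Sigma)$ at infinity has the same universal cover as $\RR^k\times M$.
\end{corollary}

This applies, for instance, to the shrinkers of Feldman-Ilmanen-Knopf \cite{FIK}. The theorem of \cite{KWcone} and its later developments \cite{KotTerm,KWisom} require smooth control of an entire conical end with compact cross-section. When $k>0$ and $\Cc$ is not flat, the cross-section of $\Cc$ is singular, and those results do not apply even if the whole cone is given. For the mean curvature flow, Liu \cite{Liu} has recently proved uniqueness of self-shrinking ends that converge to such a cylindrical cone on all of its regular part. A different kind of rigidity, for complete shrinkers that are Gromov-Hausdorff close to a nondegenerate asymptotically conical one, is proven in \cite{LYZ}.

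One should not expect Theorem \ref{thm:cone} to follow from an argument confined to the given piece, since backward uniqueness for the heat equation fails on narrow cones (see \cite{LiSverak} for Escauriaza's example).

\subsection{Asymptotically rigid ends}

Petersen and Wylie \cite{PW} call a shrinker \emph{rigid} if it is a quotient of the product of a Gaussian shrinker and an Einstein manifold. Its Ricci tensor is then parallel, with eigenvalues $0$ and $1/2$.

\begin{definition}\label{def:rigid}
An end $V$ of a shrinker $(M,g,f)$ is \emph{asymptotically rigid} if $f$ is proper and bounded below on $\overline V$, the curvature is bounded on $V$, and, for some $\delta>0$,
\[
 |\nabla\Rc|+\left|\Rc^2-\tfrac12\Rc\right|=O(f^{-\delta})\quad\text{as } f\to\infty .
\]
\end{definition}

Asymptotically conical ends are asymptotically rigid. So are the ends of $\RR^k\times N$ for any closed Einstein shrinker $N$, the products of conical ends with such an $N$, and all ends that converge smoothly to one of these at a polynomial rate.

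\begin{theorem}\label{thm:rigid}
Let $V$ be an asymptotically rigid end of $(M,g,f)$, and let $(\gt,\tilde f)$ be a second shrinker structure on $V$ such that $|\nabla^j(\gt-g)|=O(f^{-N})$ for all $j$ and $N$. Then there is a diffeomorphism $\Psi:V\to V$ such that $\Psi^*\gt=g$ wherever $f$ is sufficiently large.
\end{theorem}

Two shrinkers asymptotic to the same regular cone automatically agree to infinite order (see the proof of Lemma \ref{lem:coneunique}), so Theorem \ref{thm:rigid} contains the main theorem of \cite{KWcone}. Taking $g$ to be a round cylinder gives the uniqueness near infinity proven in \cite{KWcyl}. We do not need the fibers to be round or stable, and neither metric has to be a product. In particular, a complete shrinker which agrees to infinite order along an end with $\RR^k\times N$, for any closed Einstein shrinker $N$, has the same universal cover as $\RR^k\times N$.

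One would like to have Theorem \ref{thm:cone} for arbitrary singular cones and Theorem \ref{thm:rigid} for all ends of bounded curvature. We prove neither. Our Carleman estimate needs $f$ to be almost convex at infinity, and this fails, for example, on the product of a line with a compact shrinker that is not Einstein. Nor do we remove the passage to universal covers, which is tied to the question, raised in \cite{KWisom}, whether a complete simply connected shrinker with two ends must split.

\subsection{Overview of the proofs}

\subsubsection{From a piece of the cone to all of it}
On a complete shrinker of bounded curvature, the scalar curvature at one point controls the size of the region around it on which \eqref{eq:flow} stays smooth up to $t=0$. This is a quantitative form of an observation of Enders-M\"uller-Topping \cite{EMT}. It allows us to continue the given piece analytically, without meeting a singular point, to a local isometry from the universal cover of $\Cc$ into the terminal time-slice. We are then left with a uniqueness problem on a cone whose cross-section is not compact.

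\subsubsection{A single Carleman estimate}
The proofs in \cite{KWcone,KWcyl} are parabolic. Following Escauriaza-Seregin-\v{S}ver\'ak \cite{ESS}, they first obtain Gaussian decay and then prove vanishing. We work with the elliptic equation, as Bernstein \cite{Bernstein} did for conical self-shrinkers and Deruelle \cite{Deruelle} for conical expanders. Our weights grow only polynomially at infinity, but are of size $e^{c\sqrt\alpha}$ on bounded sets, where $\alpha$ is the large parameter. One estimate therefore leads from infinite-order decay to vanishing.

This estimate loses a small power $\rho^{\eps/2}$ of the radius, so it cannot absorb the bounded coefficients which appear when the curvature does not decay. We use it twice. Applied to the PDE-ODE system of Kotschwar \cite{KotBU}, which builds on an idea of Alexakis \cite{Alexakis}, it shows that each factor $\rho^{-\eps/2}$ in the weight is worth a factor $\alpha^{-1/2}$. Applied to a second, triangular, system, it shows that a fixed power $\rho^{-\delta}$ can be gained at the cost of a fixed power of $\alpha$. For small $\eps$, these two facts force the metrics to agree. The idea of a triangular system comes from \cite{KWcyl}, where one is built from the components of $\nabla\Rm$ relative to the round cylinder. Ours is different and uses only the Ricci tensor of the background.

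\subsubsection{Structure of the paper}
In Section \ref{sec:reduction} we reduce both theorems to one statement of unique continuation, Theorem \ref{thm:uc}. We derive the two systems in Section \ref{sec:system}, prove the weighted estimates in Section \ref{sec:carleman}, and prove Theorem \ref{thm:uc} in Section \ref{sec:proof}. Appendix \ref{app:terminal} concerns the terminal time-slice of a shrinker, and Appendix \ref{app:gauge} the normalization of the soliton vector field.

\section{Reduction to a problem of unique continuation}\label{sec:reduction}

On any shrinker we write
\[
 X=\nabla f,\qquad P=2\nabla X=\Id-2\Rc,\qquad \Delta_X=\Delta-\nabla_X .
\]
Our conventions are $R_{il}=g^{jk}R_{ijkl}$ and $\Rm(u)_{il}=R_{ijkl}u^{jk}$. Since $\Lie_Xg=P$, the Lie derivative of the Levi-Civita connection is
\begin{equation}\label{eq:lieconn}
 \Lie_X\nabla=-B,\qquad B_{ij}^k=g^{kl}(\nabla_iR_{jl}+\nabla_jR_{il}-\nabla_lR_{ij}),
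\end{equation}
and $g^{ij}B^k_{ij}=0$ by the Bianchi identity. We also recall that $\Rm(X,\cdot,\cdot,\cdot)$ is an antisymmetrization of $\nabla\Rc$, and that
\begin{equation}\label{eq:curv}
 \Delta_X\nabla^j\Rm=\left(1+\tfrac j2\right)\nabla^j\Rm+\sum_{i=0}^j\nabla^i\Rm*\nabla^{j-i}\Rm ,
\end{equation}
where $*$ denotes a linear combination of metric contractions.

\subsection{Admissible regions}

Let $(\Omega,g,f)$ be a shrinker and $\rho:\Omega\to(\rho_0,\infty)$ a smooth function, with $\rho_0\geq1$. A tensor $u$ is \emph{rapidly decreasing} if $|\nabla^ju|=O(\rho^{-N})$ for all $j$ and $N$. It is \emph{small} if for each $j$ there is $\delta>0$ with $|\nabla^ju|=O(\rho^{-\delta})$. All such bounds are uniform on $\Omega$.

\begin{definition}\label{def:adm}
We call $(\Omega,g,f,\rho)$ \emph{admissible} if the following hold.
\begin{enumerate}
\item[(A1)] Each $\nabla^j\Rm$ is bounded, and $\nabla P$, $P^2-P$, $\nabla_X\Rm$ and $\Rm(P\,\cdot,\cdot,\cdot,\cdot)$ are small.
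\item[(A2)] For some $\delta_0\in(0,1]$, the functions $e_1=|\nabla\rho|^2-1$ and $e_2=2\rho^{-1}X\rho-1$ satisfy
\[
 |e_i|+|Xe_i|+\rho|\langle\nabla\rho,\nabla e_i\rangle|\leq C\rho^{-\delta_0},
\]
and
\begin{gather*}
 -C\rho^{-1-\delta_0}g\leq\nabla\nabla\rho\leq C\rho^{-1}g,\\
 |\nabla\Delta\rho|+|\nabla_{\nabla\rho}\Rm|+|\Rm(\nabla\rho,\cdot,\cdot,\cdot)|\leq C\rho^{-1-\delta_0}.
\end{gather*}
\item[(A3)] There is a smooth $\omega:\Omega\to(0,1]$ with $X\omega=0$ and $|\nabla\omega|+|\Delta\omega|\leq C\rho^{-1}\omega$, such that $\int\rho^{-N}\omega^2<\infty$ for some $N$ and the sets $\{c_1\leq\rho\leq c_2,\ \omega\geq c_3\}$ are compact for $c_1>\rho_0$ and $c_3>0$.
\end{enumerate}
\end{definition}

We decrease $\delta_0$ so that the four tensors in (A1) are $O(\rho^{-\delta_0})$. Up to errors of this size, $P$ is an orthogonal projection, $\nabla\rho$ is a unit vector, and $P\nabla\rho=\nabla\rho-2\Rc(\nabla\rho)$ equals $\nabla\rho$. Hence
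\begin{equation}\label{eq:Plower}
 P\geq d\rho\otimes d\rho-C\rho^{-\delta_0}g .
\end{equation}

\begin{theorem}\label{thm:uc}
Let $(\Omega,g,f,\rho)$ be admissible, and let $(\gt,\tilde f)$ be a shrinker structure on $\Omega$ such that $\delt\tilde f=\nabla f$ and $\gt-g$ is rapidly decreasing. Then $\gt=g$ wherever $\rho$ is sufficiently large.
\end{theorem}

We prove this in Section \ref{sec:proof}. In the rest of this section we deduce the main theorems from it.

\subsection{Proof of Theorem \ref{thm:rigid}}

By Lemma \ref{lem:gauge}, we may assume that the two vector fields agree near infinity. It thus suffices to prove the following.

\begin{lemma}\label{lem:rigidadm}
If $V$ is asymptotically rigid and $\rho=2\sqrt f$, then $\{x\in V:\rho>\rho_0\}$ is admissible for large $\rho_0$.
\end{lemma}

\begin{proof}
By \eqref{eq:shrinker},
\begin{equation}\label{eq:rho}
 \nabla\rho=2\rho^{-1}X,\qquad e_1=e_2=-4R\rho^{-2},\qquad \rho\nabla\nabla\rho=P-d\rho\otimes d\rho .
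\end{equation}
So, for large $\rho_0$, the flow lines of $X$ sweep out the region from a compact level set, and $e^{s/4}\rho\leq\rho\circ\Xi_s\leq e^{s}\rho$ for $s\geq0$. Since $\dv X$ is bounded, (A3) holds with $\omega=1$. Shi's local estimates \cite{Shi}, applied to \eqref{eq:flow}, bound every $\nabla^j\Rm$. By interpolation on unit balls, a tensor which is $O(\rho^{-\delta})$ and has bounded derivatives of all orders is small. Thus $\nabla P$ and $P^2-P=4(\Rc^2-\frac12\Rc)$ are small.

Let $K=\Rm(P\,\cdot,\cdot,\cdot,\cdot)$. By \eqref{eq:lieconn}, the Lie derivative of the $(3,1)$ curvature tensor is an antisymmetrization of $\nabla B$, and so is small. It equals
\[
 (\nabla_X\Rm)(v,w)+\tfrac12\big(\Rm(Pv,w)+\Rm(v,Pw)+[\Rm(v,w),P]\big).
\]
The commutator is an antisymmetrization of $\nabla\nabla P$ and is small. By the pair symmetry of $\Rm$, so is $\Rm(Pv,w)-\Rm(v,Pw)$. Hence $\nabla_X\Rm+K$ is small. Tracing, and using that $2P\Rc=P-P^2$, we see that $\nabla_XP$ is small. Applying $P$ to the first slot, we then see that $\nabla_XK+K$ is small. Integration along the flow lines of $X$ now shows that $K$ is small, and therefore so is $\nabla_X\Rm$. This proves (A1).

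By \eqref{eq:rho}, $\nabla_{\nabla\rho}\Rm$ and $\Rm(\nabla\rho,\cdot,\cdot,\cdot)$ are $O(\rho^{-1-\delta_0})$ for some $\delta_0>0$. The argument for \eqref{eq:Plower} therefore applies, and the rest of (A2) follows from \eqref{eq:Plower} and \eqref{eq:rho}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:cone}}

Write $\Ct_a=\RR^k\times(a,\infty)\times\widetilde\Sigma$ and $X_c=\frac12(r\partial_r+y\cdot\partial_y)$. We say that a metric $g$ on $\Ct_a$ \emph{flows into the cone} if it is a shrinker with $\nabla f=X_c$, and $g=g(-1)$ for a smooth Ricci flow on $\Ct_a\times[-1,0]$ with
\begin{equation}\label{eq:decay}
 g(0)=g_c,\qquad |\nabla^j\Rm(g(t))|\leq C_jr^{-2-j}\quad\text{for all } j .
\end{equation}

\begin{lemma}\label{lem:coneunique}
Two metrics $g$ and $\gt$ which flow into the cone agree for large $r$.
\end{lemma}

\begin{proof}
Integrating the flow and using \eqref{eq:decay} gives $|\nabla_c^j(g(t)-g_c)|\leq C_jr^{-2-j}$. Each $\partial_t^mg(t)$, $m\geq1$, is a universal contraction of curvature and its derivatives, and $|\nabla_c^j\partial_t^mg(t)|\leq C_{j,m}r^{-2m-j}$. The same holds for $\gt(t)$. All of these time derivatives agree at $t=0$, so, by Taylor's formula, $\gt-g$ is rapidly decreasing in $r$.

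It remains to check that $g$ is admissible with $\rho=r$. The tensors $\Rm$ and $P-\Id$ are small, and so is $\nabla_X\Rm$ by \eqref{eq:curv}. This gives (A1). Next, $e_2=0$, $e_1=O(r^{-2})$, $\nabla e_1=O(r^{-3})$, and
\[
 Xe_1=-P(\nabla r,\nabla r)+|\nabla r|^2=2\Rc(\nabla r,\nabla r)=O(r^{-2}).
\]
Also $\nabla\nabla r=rg_\Sigma+O(r^{-3})$ and $\nabla\Delta r=O(r^{-2})$. With \eqref{eq:decay}, this gives (A2).

Since $\Sigma$ is closed, there is a smooth $d\geq0$ on $\widetilde\Sigma$, with bounded gradient and Hessian, which differs from the distance to a point by a bounded amount. The volume of $\widetilde\Sigma$ grows at most exponentially, so (A3) holds with $\omega=e^{-\Lambda d}(1+|y|^2/r^2)^{-k}$ for large $\Lambda$. Now apply Theorem \ref{thm:uc}.
\end{proof}

\begin{proposition}\label{prop:develop}
If $(M,g,f)$ satisfies (a) or (b) of Theorem \ref{thm:cone}, there is a local diffeomorphism $J:\Ct_a\to M$, for some $a$, such that $J^*g$ flows into the cone.
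\end{proposition}

\begin{proof}
Assume (b). By \cite[Proposition 2.1]{KWcone}, in the form given in \cite[Proposition 2.1]{KWisom}, a neighborhood of infinity in the end can be identified with $(a,\infty)\times\Sigma'$ so that $\nabla f=\frac r2\partial_r$ and \eqref{eq:flow} extends smoothly to $t=0$ and satisfies \eqref{eq:decay}. As $\Sigma$ and $\Sigma'$ are complete and real-analytic, their universal covers are isometric \cite{Myers}. Lift to the cover and take the product with $\RR^k$.

Assume (a). Let $\Reg\subset M$ be the open set of points near which the curvature of $g(t)$ stays bounded as $t\nearrow0$. On $\Reg$ the flow extends smoothly to $t=0$, and $g_0=g(0)$ is real-analytic \cite{KotBando}. By Lemma \ref{lem:piece}, there is an isometry $J$ from a small ball in $\Ct_0$ into $(\Reg,g_0)$. If $\Cc$ is flat, Lemma \ref{lem:eps} with $\ell\to\infty$ shows that $M$ is flat. We may then take any local isometry $(\Ct_0,g_c)\to M$, since $g_c$ itself flows into the cone. So suppose that $\Cc$ is not flat.

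Suppose that $J$ has been continued as a local isometry along a path in $\Ct_0$ up to a point $x$. The scalar curvature of $g_0$ at $J(x)$ is at most $Cr(x)^{-2}$. So Lemma \ref{lem:eps} applies at $J(x)$ with $\ell=c_1r(x)$, where $c_1>0$ is independent of $x$, and gives
\begin{equation}\label{eq:nbhd}
 |\Rm|\leq\ell^{-2}\quad\text{on } B_{g(-\ell^2)}(J(x),\ell)\times[-\ell^2,0).
\end{equation}
In particular, a $g_0$-ball about $J(x)$ of radius comparable to $r(x)$ is relatively compact in $\Reg$. By analyticity, $\exp_{J(x)}\circ\, dJ\circ\exp_x^{-1}$ extends $J$ to a ball about $x$ whose radius is bounded below along the path. Thus $J$ can be continued along every path. Since $\Ct_0$ is simply connected, we obtain a local isometry $J:\Ct_0\to(\Reg,g_0)$. By \eqref{eq:nbhd} and Shi's estimates, $J^*g(t)$ satisfies \eqref{eq:decay} on $\Ct_a\times[-1,0]$ for large $a$.

It remains to arrange that $J^*X=X_c$. Along \eqref{eq:flow}, we have $\nabla^{g(t)}X=\frac12\Id+t\Rc(g(t))$. Letting $t\nearrow0$, we see that $J^*X-X_c$ is $g_c$-parallel, and so is the gradient of a function with vanishing Hessian. On a slice $\{y=\mathrm{const}\}$, such a function has the form $ru+\mathrm{const}$, where $\nabla\nabla u=-ug_\Sigma$ on $\widetilde\Sigma$. Since $\Cc$ is not flat, $\dim\Sigma\geq2$ and $\widetilde\Sigma$ is not the unit sphere, so $u=0$ by Obata's theorem \cite{Obata}. Hence $J^*X-X_c$ is a constant vector in $\RR^k$. We remove it by composing $J$ with a translation.
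\end{proof}

The first assertion of Theorem \ref{thm:cone} follows from Proposition \ref{prop:develop} and Lemma \ref{lem:coneunique}. Shrinkers are real-analytic \cite{KotBando}, and complete real-analytic manifolds with isometric open subsets have isometric universal covers \cite{Myers}. This gives the second. \qed

\section{A PDE-ODE system}\label{sec:system}

In Sections \ref{sec:system}--\ref{sec:proof} we assume the hypotheses of Theorem \ref{thm:uc} and take $\rho_0$ so large that $g/2\leq\gt\leq2g$. Norms, traces and integrals are those of $g$.

\subsection{Elements of the prolonged system}

Let $h=\gt-g$, $A=\delt-\nabla$, and $S_j=\delt^j\Rmt-\nabla^j\Rm$, where each curvature tensor has its indices lowered by its own metric. These tensors are rapidly decreasing. Set
\[
 H_m=\sum_{j\leq m}|\nabla^jh|,\qquad G_m=\sum_{j\leq m}|S_j| .
\]
Directly from the definitions,
\begin{equation}\label{eq:algebraic}
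 |A|\leq CH_1,\qquad G_j\leq CH_{j+2},\qquad |S_{j+1}-\nabla S_j|\leq CH_1 .
\end{equation}
Although $X$ is unbounded, the two structures share it, so
\begin{equation}\label{eq:AX}
 |A(X,\cdot)|=|\delt X-\nabla X|=|\gt^{-1}\Rct-g^{-1}\Rc|\leq CH_2 .
\end{equation}

\begin{lemma}\label{lem:pdeode}
For every $j\geq0$,
\begin{equation}\label{eq:pdeode}
 |\Delta_XS_j|\leq C(G_j+H_2),\qquad |\nabla_X\nabla^jh|\leq C(G_j+H_j).
\end{equation}
\end{lemma}

\begin{proof}
Subtract the two instances of \eqref{eq:curv}. The right sides differ by $O(G_j+H_0)$. The remaining term is $(\widetilde\Delta_X-\Delta_X)\delt^j\Rmt$, whose coefficients are controlled by $h$, $A$, $\nabla A$ and $A(X,\cdot)$. It is $O(H_2)$ by \eqref{eq:AX}.

Subtracting the two soliton equations gives
\begin{equation}\label{eq:lieh}
 \Lie_Xh=h-2(\Rct-\Rc),\qquad\text{where}\quad \Lie_Xh=\nabla_Xh+h-\Rc\circ h-h\circ\Rc .
\end{equation}
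Differentiate $j$ times. We have $|\nabla^j(\Rct-\Rc)|\leq C(G_j+H_j)$ and, for any tensor $u$, $[\nabla_X,\nabla]u=P*\nabla u+\nabla\Rc*u$. The second inequality follows.
\end{proof}

\subsection{A triangular system}

Write $u\approx v$ if $|u-v|\leq C\rho^{-\delta}H_m$ for some $\delta>0$ and $m$. Any expression at least quadratic in $h$ and its derivatives is $\approx0$, as is the product of a small tensor with a derivative of $h$. By (A1), the tensors $\nabla P$, $\nabla_XP$ and $B$ are small, and
\begin{equation}\label{eq:slot}
 \text{applying $P$ to one of the four curvature slots of $\nabla^j\Rm$ gives a small tensor.}
\end{equation}
Define
\[
 T_{il}=P^{jk}(\widetilde R_{ijkl}-R_{ijkl}),\qquad \eta^k=P^{ij}A_{ij}^k,\qquad W^k=g^{ij}A^k_{ij}.
\]
The tensor $T$ is symmetric.

\begin{lemma}\label{lem:triangular}
We have
\begin{align}
 \Delta_XT+2\Rm(T)-T&\approx0,\label{eq:T}\\
 \Lie_X\eta+\eta&\approx2\dv T-\nabla\tr T,\label{eq:eta}\\
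 \Lie_XW&\approx-\eta,\label{eq:W}\\
 \Delta_Xh+2\Rm(h)&\approx\Lie_Wg.\label{eq:h}
\end{align}
\end{lemma}

\begin{proof}
We first claim that
\begin{equation}\label{eq:commute}
 P^{jk}(\delt_p\widetilde R_{ijkl}-\nabla_pR_{ijkl})\approx\nabla_pT_{il},\qquad
 P^{jk}(\widetilde\Delta_X\widetilde R_{ijkl}-\Delta_XR_{ijkl})\approx\Delta_XT_{il}.
\end{equation}
Terms in which a derivative falls on $P$ are $\approx0$. Up to quadratic terms, $(\delt-\nabla)\Rmt$ and $(\widetilde\Delta_X-\Delta_X)\Rmt$ are sums of terms in which $h$, $A$, $\nabla A$ or $A(X,\cdot)$ acts on at most one curvature slot of $\Rm$ or one of its derivatives. At least one of the slots $j$, $k$ is left for $P$, so these terms are $\approx0$ by \eqref{eq:slot} and \eqref{eq:AX}. This proves the claim.

By Hamilton's formula for the evolution of the curvature, the case $j=0$ of \eqref{eq:curv} has the form
\[
 \Delta_XR_{ijkl}=R_{ijkl}-2g^{pp'}g^{qq'}R_{ipql}R_{p'jkq'}+E_{ijkl},
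\]
where $E$ is a sum of quadratic terms in which $j$ and $k$ lie on different factors. Subtract this from the same equation for $\gt$ and contract with $P^{jk}$. Modulo quadratic terms, the difference of two products is obtained by varying one factor, or one inverse metric, at a time. Whenever an unvaried curvature factor carries $j$ or $k$, the result is $\approx0$ by \eqref{eq:slot}. This disposes of $E$, and of the displayed product except when its last factor is varied. That contributes $-2\Rm(T)$. With \eqref{eq:commute}, we obtain \eqref{eq:T}.

By \eqref{eq:lieconn}, $\Lie_XA=-(\widetilde B-B)$. Since $\Lie_Xg^{ij}=-P^{ij}$ and $g^{ij}B_{ij}=\gt^{ij}\widetilde B_{ij}=0$,
\[
 \Lie_XW=-\eta-(g^{ij}-\gt^{ij})\widetilde B_{ij}\approx-\eta ,
\]
which is \eqref{eq:W}. Next, $\Lie_XP^{ij}=\nabla_XP^{ij}-(P^2)^{ij}$ differs from $-P^{ij}$ by a small tensor, so
\[
 \Lie_X\eta+\eta\approx-P^{ij}(\widetilde B-B)_{ij}.
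\]
The contracted Bianchi identity $\nabla_iR_{jl}-\nabla_lR_{ij}=-g^{pq}\nabla_pR_{lijq}$ gives
\[
 P^{ij}B^k_{ij}=g^{kl}g^{pq}P^{ij}(\nabla_lR_{pijq}-2\nabla_pR_{lijq}).
\]
The same holds for $\widetilde B$, with the same symmetric tensor $P^{ij}$. Subtracting, and using \eqref{eq:slot} and \eqref{eq:commute}, gives \eqref{eq:eta}.

Finally, $W=\dv h-\frac12\nabla\tr h$ up to quadratic terms, so the linearization of the Ricci tensor reads
\[
 -2(\Rct-\Rc)\approx\Delta h+2\Rm(h)-\Rc\circ h-h\circ\Rc-\Lie_Wg .
\]
Combining this with \eqref{eq:lieh} gives \eqref{eq:h}.
\end{proof}

\section{Carleman estimates}\label{sec:carleman}

Throughout this section $Q$ is either a constant, acting on any tensor bundle, or the sum of $2\Rm$ and a constant, acting on symmetric two-tensors. The constants range over a fixed bounded set. In both cases $Q$ is bounded and self-adjoint, and
\[
 |\nabla_XQ|+\rho|\nabla_{\nabla\rho}Q|\leq C\rho^{-\delta_0}.
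\]

\subsection{A weight function of polynomial growth}

Fix $0<\eps\leq\delta_0/2$. For $\alpha\geq1$, define functions of $\rho\geq1$ by
\[
 a=\alpha(2-\rho^{-\eps}),\qquad b=\left(1+\frac{16a}{\rho^2}\right)^{1/2},\qquad
 \phi'=\frac{\rho(b-1)}4=\frac{4a}{\rho(b+1)} .
\]
We choose the additive constant in $\phi$ later. The weight is designed so that
\begin{equation}\label{eq:eikonal}
 (\phi')^2+\frac{\rho\phi'}2=a .
\end{equation}
Since $\alpha\leq a\leq2\alpha$ and $\rho b$ is increasing, we have
\begin{equation}\label{eq:phibounds}
 \frac{\alpha}{\sqrt\alpha+\rho/2}\leq\phi'\leq\min\left\{\sqrt{2\alpha},\frac{4\alpha}\rho,\frac{\rho b}4\right\},\qquad
 \phi''\geq-\frac14,\qquad 1\leq b\leq C\sqrt\alpha .
\end{equation}
Each of $u=a,b,\phi'$ satisfies $\rho|u'|+\rho^2|u''|\leq Cu$. Here and below, constants are independent of $\alpha$. Note that $e^\phi$ grows no faster than $\rho^{4\alpha}$.

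\begin{lemma}\label{lem:carleman}
There is $\rho_1$, depending on $\eps$ but not on $\alpha$, such that
\begin{equation}\label{eq:carleman}
 \int\rho^{-\eps}\big(\alpha|u|^2+|\nabla u|^2\big)e^{2\phi}\leq C\int|(\Delta_X+Q)u|^2e^{2\phi}
\end{equation}
for all $u$ with compact support in $\{\rho>\rho_1\}$.
\end{lemma}

\begin{proof}
Let $v=e^\phi u$ and $Z=\nabla\phi+X/2$. Then $e^\phi(\Delta_X+Q)u=\mathcal Sv+\mathcal Av$, where
\[
 \mathcal S=\Delta+\mathcal U,\qquad \mathcal A=-2\nabla_Z-\dv Z,\qquad
 \mathcal U=|\nabla\phi|^2+X\phi+\tfrac12\Delta f+Q .
\]
Integration by parts gives
\begin{equation}\label{eq:commutator}
\begin{split}
 2\int\langle\mathcal Sv,\mathcal Av\rangle=\int\Big(&4\nabla_iZ_j\langle\nabla_iv,\nabla_jv\rangle
 +4Z^j\langle[\nabla_i,\nabla_j]v,\nabla_iv\rangle\\
 &+2\langle\nabla_{\nabla\dv Z}v,v\rangle+2\langle(\nabla_Z\mathcal U)v,v\rangle\Big).
\end{split}
\end{equation}
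We estimate the four terms, using $\phi'\leq\rho b/4$ throughout. By \eqref{eq:Plower}, \eqref{eq:phibounds} and (A2),
\[
 \nabla Z=\tfrac14P+\phi''d\rho\otimes d\rho+\phi'\nabla\nabla\rho\geq-Cb\rho^{-\delta_0}g .
\]
By (A1) and (A2), $|\Rm(Z,\cdot,\cdot,\cdot)|\leq Cb\rho^{-\delta_0}$. Differentiating $\dv Z=\frac14\tr P+\phi''|\nabla\rho|^2+\phi'\Delta\rho$ shows that $|\nabla\dv Z|\leq Cb\rho^{-\delta_0}$ as well.

For the last term, \eqref{eq:eikonal} and $\Delta f=n/2-R$ give
\[
 \mathcal U=a+(\phi')^2e_1+\frac{\rho\phi'}2e_2+\frac n4-\frac R2+Q .
\]
We have $Z\rho=\frac14\rho b\,(1+O(\rho^{-\delta_0}))$, while $Ze_i$, $ZR$ and $\nabla_ZQ$ are $O(b\rho^{-\delta_0})$. The coefficients of $e_1$ and $e_2$ are $O(\alpha)$, with derivatives $O(\alpha/\rho)$. Since $a'=\eps\alpha\rho^{-1-\eps}$, it follows that
\[
 \nabla_Z\mathcal U\geq\frac\eps4\alpha b\rho^{-\eps}-C\alpha b\rho^{-\delta_0}.
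\]
Put $w=b\rho^{-\eps}$. As $\rho^{\eps-\delta_0}\leq\rho_1^{-\delta_0/2}$ on the support of $v$, we conclude that
\begin{equation}\label{eq:positive}
 \int|\mathcal Sv+\mathcal Av|^2\geq\int|\mathcal Sv|^2+\frac\eps2\alpha\int w|v|^2
 -C\rho_1^{-\delta_0/2}\int w\big(|\nabla v|^2+\alpha|v|^2\big).
\end{equation}

Now $|\mathcal U|\leq C\alpha$, $|\Delta w|\leq Cw$ and $w^2\leq C\alpha w$. Therefore
\begin{equation}\label{eq:gradient}
\begin{split}
 \int w|\nabla v|^2&=\int\Big(-w\langle\mathcal Sv,v\rangle+w\langle\mathcal Uv,v\rangle+\tfrac12|v|^2\Delta w\Big)\\
 &\leq\int|\mathcal Sv|^2+C\alpha\int w|v|^2 .
\end{split}
\end{equation}
For large $\rho_1$, this lets us absorb the last term of \eqref{eq:positive}. Using \eqref{eq:gradient} once more,
\[
 \int w\big(\alpha|v|^2+|\nabla v|^2\big)\leq C\int|\mathcal Sv+\mathcal Av|^2 .
\]
Since $b\geq1$ and $e^\phi|\nabla u|\leq|\nabla v|+C\sqrt\alpha|v|$, this implies \eqref{eq:carleman}.
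\end{proof}

\subsection{Estimates for rapidly decreasing tensors}

With $\rho_1$ as in the next proposition, normalize $\phi$ by $\phi(\rho_1+1)=0$ and define
\[
 \|u\|_s^2=\int_{\{\rho>\rho_1\}}|u|^2\rho^{2s}e^{2\phi}\omega^2 .
\]
This is nondecreasing in $s$ and, by (A3), finite when $|u|=O(\rho^{-N})$ for all $N$.

\begin{proposition}\label{prop:estimates}
There is $\rho_1=\rho_1(\eps)$ with the following property. Let $u$ be rapidly decreasing, and let $s$, $s\pm\sigma\in[-1,1]$. Then, for all large $\alpha$,
\begin{align}
 \|u\|_{s-\eps/2}&\leq C\alpha^{-1/2}\|(\Delta_X+Q)u\|_s+C,\label{eq:pde}\\
 \|u\|_s&\leq C\alpha^{-1/2}\|\nabla_Xu\|_s+C,\label{eq:ode}\\
 \|\nabla u\|_s&\leq C\|\Delta_Xu\|_s+C\alpha^{1/2}(\|u\|_s+1),\label{eq:energy}\\
 \|\nabla u\|_s^2&\leq C\|u\|_{s+\sigma}\|\nabla^2u\|_{s-\sigma}+C\alpha(\|u\|_s^2+1),\label{eq:interp}
\end{align}
whenever the right sides are finite. The constants may depend on $u$ and $\eps$.
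\end{proposition}

\begin{proof}
We first prove these for $u$ with compact support in $\{\rho>\rho_1\}$, with no additive constants and with $C$ independent of $u$. Let $\mu=\rho^s\omega$. Since $X\mu=\frac s2(1+e_2)\mu$,
\[
 \left|(\Delta_X+Q+\tfrac s2)(\mu u)-\mu(\Delta_X+Q)u\right|\leq C\rho^{-\delta_0}\mu\,(|u|+|\nabla u|).
\]
Apply Lemma \ref{lem:carleman} to $\mu u$, with $Q+s/2$ in place of $Q$. For large $\rho_1$ and $\alpha$, the error is absorbed by the left side, and we obtain \eqref{eq:pde}.

Let $w=\mu^2e^{2\phi}$ now denote the full weight. By \eqref{eq:phibounds}, $\frac23\sqrt\alpha\leq\rho\phi'\leq4\alpha$. As $\dv X$ is bounded, for large $\rho_1$ and $\alpha$ we have
\[
 c\sqrt\alpha\,w\leq\dv(wX)\leq C\alpha w,\qquad |\nabla w|\leq C\sqrt\alpha\,w,\qquad |\Delta w|\leq C\alpha w .
\]
The other three estimates follow by Cauchy-Schwarz from the identities
\begin{align*}
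 \int|u|^2\dv(wX)&=-2\int w\langle\nabla_Xu,u\rangle,\\
 \int w|\nabla u|^2&=-\int w\langle\Delta_Xu,u\rangle+\frac12\int|u|^2\big(\Delta w+\dv(wX)\big),\\
 \int w|\nabla u|^2&=-\int w\langle\Delta u,u\rangle+\frac12\int|u|^2\Delta w .
\end{align*}

For general $u$, take a smooth $\zeta:\RR\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, and a smooth $\chi(\rho)$ which vanishes for $\rho\leq\rho_1+\frac12$ and equals $1$ for $\rho\geq\rho_1+1$. Let $\zeta_j=\zeta(\rho/j)\,\zeta(-j^{-1}\log\omega)$. By (A2) and (A3), $\chi\zeta_j$ has compact support, and $\nabla\zeta_j$, $\Delta\zeta_j$ and $X\zeta_j$ are uniformly bounded and tend to zero pointwise. Apply the above to $\chi\zeta_ju$ and let $j\to\infty$, using dominated convergence. The errors due to $\chi$ are supported where $\rho\leq\rho_1+1$. There $e^\phi\leq1$, so they give the additive constants.
\end{proof}

\section{Proof of unique continuation}\label{sec:proof}

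We now prove Theorem \ref{thm:uc}. Let
\[
 N_s=\|H_2\|_s+1 .
\]
This quantity depends on $\alpha$ and $\eps$, and we will show that $N_0$ grows at most polynomially in $\alpha$. All inequalities below hold for $\alpha$ sufficiently large. Their constants may depend on $\eps$, but the exponents of $\alpha$ do not.

\subsection{Consequences of the PDE-ODE system}

Apply \eqref{eq:ode} to $\nabla^jh$ for $j\leq m$ and use \eqref{eq:pdeode}. For large $\alpha$, the terms involving $H_m$ on the right are absorbed, leaving
\begin{equation}\label{eq:HG}
 \|H_m\|_s\leq C\|G_m\|_s+C .
\end{equation}
By \eqref{eq:algebraic}, \eqref{eq:pdeode} and \eqref{eq:energy}, $\|G_{j+1}\|_s\leq C\alpha^{1/2}(\|G_j\|_s+N_s)$, and $\|G_0\|_s\leq CN_s$. Induction and \eqref{eq:HG} give
\begin{equation}\label{eq:derivatives}
 \|G_m\|_s+\|H_m\|_s\leq C\alpha^{m/2}N_s\qquad\text{for each } m .
\end{equation}
Next, apply \eqref{eq:pde} with $Q=0$ to $S_0$, $S_1$ and $S_2$. By \eqref{eq:pdeode} and \eqref{eq:HG},
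\[
 \|G_2\|_{s-\eps/2}\leq C\alpha^{-1/2}\|G_2\|_s+C .
\]
Iterating this $q$ times from $s=0$, and using \eqref{eq:HG} and \eqref{eq:derivatives} with $m=2$, we obtain
\begin{equation}\label{eq:gain}
 N_{-q\eps/2}\leq C\alpha^{1-q/2}N_0+C\qquad\text{whenever } q\eps/2\leq1 .
\end{equation}

\subsection{Consequences of the triangular system}

Call a tensor $u$ \emph{controlled} if each $|\nabla^ju|$ is bounded by $CH_m$ for some $m$. The tensors $h$, $T$, $\eta$ and $W$ are controlled. Call $u$ \emph{negligible} if there are $\delta\in(0,\frac12]$ and $p\geq0$ such that, for every sufficiently small $\eps$,
\[
 \|u\|_\delta\leq C\alpha^pN_{-\delta}\qquad\text{for all large }\alpha .
\]
The point of the definition is that $\delta$ and $p$ do not depend on $\eps$. The inequality persists if $\delta$ is decreased, so negligible tensors are closed under sums and under multiplication by bounded tensors.

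\begin{lemma}\label{lem:negligible}
If $u\approx0$, then $u$ is negligible. If $u$ is controlled, then:
\begin{enumerate}
\item[(1)] if $u$ is negligible, so is $\nabla u$;
\item[(2)] if $\nabla_Xu+Lu$ is negligible for some bounded endomorphism $L$, so is $u$;
\item[(3)] if $(\Delta_X+Q)u$ is negligible, so is $u$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $|u|\leq C\rho^{-2\delta}H_m$, then $\|u\|_\delta\leq C\|H_m\|_{-\delta}\leq C\alpha^{m/2}N_{-\delta}$ by \eqref{eq:derivatives}. For (1), use \eqref{eq:interp} with $s=\delta/4$ and $\sigma=3\delta/4$. Since $\|\nabla^2u\|_{-\delta/2}\leq C\alpha^{m/2}N_{-\delta/2}$ for some $m$, this bounds $\|\nabla u\|_{\delta/4}$ by a fixed power of $\alpha$ times $CN_{-\delta/4}$. Statement (2) follows from \eqref{eq:ode}, the term $Lu$ being absorbed for large $\alpha$. Statement (3), with $\delta/2$ in place of $\delta$, follows from \eqref{eq:pde} as soon as $\eps\leq\delta$.
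\end{proof}

We apply this to the equations of Lemma \ref{lem:triangular} in order, noting that $\Lie_X-\nabla_X$ is a bounded endomorphism. By \eqref{eq:T}, $T$ is negligible, and hence so is $\nabla T$. By \eqref{eq:eta}, $\eta$ is negligible. By \eqref{eq:W}, so are $W$ and $\nabla W$. By \eqref{eq:h}, so are $h$, $\nabla h$ and $\nabla^2h$. Thus there are $\delta\in(0,\frac12]$ and $p\geq0$ such that, for every sufficiently small $\eps$,
\begin{equation}\label{eq:loss}
 N_0\leq C\alpha^pN_{-\delta}.
\end{equation}

\subsection{The vanishing of $h$}

Choose an integer $q>2p+2$, and then fix $\eps$ so small that \eqref{eq:loss} holds and $q\eps/2\leq\delta$. By \eqref{eq:gain},
\[
 N_0\leq C\alpha^pN_{-q\eps/2}\leq C\alpha^{p+1-q/2}N_0+C\alpha^p .
\]
Since $N_0$ is finite and $p+1-q/2<0$, it follows that $N_0\leq C\alpha^p$ for all large $\alpha$. On the other hand, \eqref{eq:phibounds} shows that $\phi\geq c\sqrt\alpha$ on each compact subset of $\{\rho>\rho_1+1\}$, with $c>0$ depending on the subset. If $h$ were nonzero somewhere in this region, we would have $N_0\geq ce^{c\sqrt\alpha}$. So $h\equiv0$ on $\{\rho>\rho_1+1\}$, and Theorem \ref{thm:uc} is proved. \qed

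\appendix

\section{The terminal time-slice of a shrinker}\label{app:terminal}

Here $(M,g,f)$ is complete with $|\Rm|\leq K$, so that the flow \eqref{eq:flow} satisfies $|\Rm|\leq K/|t|$. We use the following known facts.
\begin{enumerate}
\item[(i)] $R\geq0$ \cite{Chen}, $f$ is proper and grows quadratically \cite{CaoZhou}, and the flow is $\kappa$-noncollapsed at all scales for some $\kappa>0$ \cite{LiWang}.
\item[(ii)] The heat kernel of the flow satisfies $\mathcal H(x,t;y,s)\geq(4\pi(t-s))^{-n/2}e^{-l}$, where $l$ is the reduced distance from $(x,t)$ to $(y,s)$ \cite{Perelman,CTY}.
\item[(iii)] (Pseudolocality \cite{Perelman,CTY}.) There is $\theta=\theta(n)>0$ such that, if $B_{g(t_0)}(x,L)$ is sufficiently $C^2$-close to a Euclidean ball after rescaling to unit size, then
\[
 |\Rm|(y,t)\leq\tfrac14(t-t_0)^{-1}+(\theta L)^{-2}
\]
whenever $0<t-t_0\leq(\theta L)^2$ and $d_{g(t)}(x,y)\leq\theta L$.
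\end{enumerate}

\begin{lemma}\label{lem:eps}
There is $c>0$ such that, if $R(x,t)\leq c\ell^{-2}$ for some $t\in[-\ell^2,0)$, then $|\Rm|\leq\ell^{-2}$ on $B_{g(-\ell^2)}(x,\ell)\times[-\ell^2,0)$.
\end{lemma}

\begin{proof}
By self-similarity we may take $\ell=1$. Suppose that the conclusion fails at points $x_j$ with $R(x_j,t_j)\to0$ and $t_j\in[-1,0)$. By (i) and Hamilton's compactness theorem \cite{Hamilton}, the pointed flows $(M,g(t),x_j)$ subconverge to a complete noncollapsed flow on $(-\infty,0)$ with $R\geq0$ and $|\Rm|\leq K/|t|$.

Join $(x_j,t_j)$ to any $(y,-2)$ with $y\in B_j=B_{g(-2)}(x_j,1)$ by a path which stays at $x_j$ during $[-3/2,t_j]$. Since $\int_{-2}^{t_j}\sqrt{t_j-t}\,|t|^{-1}dt\leq C$, the reduced distance is bounded independently of $j$. As $R$ is a nonnegative supersolution of the heat equation, (ii) gives
\[
 R(x_j,t_j)\geq C^{-1}\int_{B_j}R(\cdot,-2)\,d\mu_{g(-2)} .
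\]
So the limit has $R=0$ on a ball at time $-2$. By the strong maximum principle, it is Ricci-flat, and hence static, for $t\leq-2$. The bound $K/|t|$ then shows that it is flat at these times. Being noncollapsed at all scales, it is $\RR^n$.

Thus (iii) applies at $(x_j,-2)$ for any fixed $L$, once $j$ is large. Taking $L$ large gives $|\Rm|(y,t)\leq\frac12$ for $t\in[-1,0)$ and $d_{g(t)}(x_j,y)\leq\theta L$. Under this bound, lengths change by at most a dimensional factor on $[-1,0)$, so $B_{g(-1)}(x_j,1)$ remains in this region. This is a contradiction.
\end{proof}

Recall the set $\Reg$ and the metric $g_0$ from the proof of Proposition \ref{prop:develop}.

\begin{lemma}\label{lem:piece}
If $M$ contains a piece of $\Cc$ at infinity, then some ball in $\Cc$ is isometric to an open subset of $(\Reg,g_0)$.
\end{lemma}

\begin{proof}
Let $\tau_j=\lambda_j^{-2}$ and $s_j=-\log\tau_j$. Define $\Phi_j'=\Xi_{-s_j}\circ\Phi_j$ and $x_j=\Phi_j'(x_0)$, so that $(\Phi'_j)^*g(-\tau_j)\to g_c$ uniformly. Since $\frac{d}{ds}(e^{-s}f\circ\Xi_s)=-e^{-s}R\circ\Xi_s$,
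\[
 f(x_j)\leq\lambda_j^{-2}f(\Phi_j(x_0))+\sup_MR\leq C .
\]
So we may assume that $x_j\to x_\infty$ in $M$.

We claim that $R_j=R(x_j,-\tau_j)$ is bounded. If not, pass to a subsequence with $R_j\to\infty$ and put $\ell_j^2=c/R_j$. If $\tau_j\geq\ell_j^2$, use the bound $K/|t|$. Otherwise use that bound together with Lemma \ref{lem:eps}. Either way, $|\Rm|\leq CR_j$ for all $t\leq-\tau_j$ on a ball about $x_j$ of radius comparable to $\ell_j$. By Shi's estimates and noncollapsing, balls of a fixed radius about $x_j$ in the metrics $R_jg(-\tau_j)$ subconverge smoothly to a ball with scalar curvature $1$ at its center. But $\Phi_j'$ shows that these balls are $(1+o(1))$-bi-Lipschitz to Euclidean ones, so the limit is flat. This proves the claim.

Lemma \ref{lem:eps} now applies at each $x_j$ with one fixed $\ell$. Hence a neighborhood of $x_\infty$ lies in $\Reg$, and $g(-\tau_j)\to g_0$ smoothly there. On a small ball about $x_0$, the maps $\Phi_j'$ take values in this neighborhood and subconverge to a distance-preserving map onto a $g_0$-ball. Such a map is a smooth isometry by the Myers-Steenrod theorem.
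\end{proof}

\section{Normalizing the soliton vector field}\label{app:gauge}

For round cylinders, the following lemma is proven in \cite{KWcyl}. The second step below is the wave-operator construction of a conjugacy between two flows \cite{Nelson}.

\begin{lemma}\label{lem:gauge}
Under the hypotheses of Theorem \ref{thm:rigid}, there is a diffeomorphism $\Psi$ of $V$ such that, where $\rho=2\sqrt f$ is large, $\Psi^*\gt-g$ is rapidly decreasing and $\Psi^*(\delt\tilde f)=\nabla f$.
\end{lemma}

\begin{proof}
We work where $\rho$ is large and use Lemma \ref{lem:rigidadm}. Vector fields are cut off to vanish near $\partial V$ before they are used to generate diffeomorphisms of $V$. Let $\Xt=\delt\tilde f$ and $D=\Xt-X$.

\emph{Step 1: we may assume that $D$ is rapidly decreasing.} Since $\delt\Xt$ is bounded, integration along the flow lines of $X$ gives $|\Xt|=O(\rho)$. Hence
\[
 \nabla D=(\delt\Xt-\nabla X)-A(\cdot,\Xt)
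\]
is rapidly decreasing, where $A=\delt-\nabla$. It follows that $D$ is bounded and, by the Ricci identity, that $\Rc(D)$ is rapidly decreasing. So $\Lie_D\gt$ and $[D,\Xt]-D/2$ are rapidly decreasing. Let $\Theta_t$ be the flow of $D$, which preserves $D$. Modulo rapidly decreasing tensors, $\Theta_t^*\gt=\gt$ and $\Theta_t^*\Xt=\Xt+tD/2$ for $|t|\leq2$. Replace $(\gt,\tilde f)$ by its pull-back under $\Theta_{-2}$.

\emph{Step 2: conjugating the flows.} Let $\widetilde\Xi_s$ be the flow of $\Xt$ and $Y_s=-\widetilde\Xi_s^*D$ for $s\geq0$. All derivatives of $\Xt$ of positive order are bounded, so pulling back by $\widetilde\Xi_s$ increases local $C^j$ norms by a factor at most $C_je^{C_js}$. Also $\rho\circ\widetilde\Xi_s\geq e^{s/4}\rho$. As $D$ is rapidly decreasing,
\[
 |\nabla^jY_s|\leq C_{j,N}e^{-s}\rho^{-N}\qquad\text{for all } j \text{ and } N .
\]
Therefore the flow $\Psi_s$ of the time-dependent field $Y_s$ converges smoothly as $s\to\infty$ to a diffeomorphism $\Psi$ at bounded distance from the identity, and
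\[
 \Psi^*\gt-\gt=\int_0^\infty\Psi_s^*(\Lie_{Y_s}\gt)\,ds
\]
is rapidly decreasing. Where $\rho$ is large, $\widetilde\Xi_s\circ\Psi_s$ is the flow of $\Xt-D=X$. Hence $\widetilde\Xi_s\circ\Psi_{s+t}=\Psi_t\circ\Xi_s$. Letting $t\to\infty$ gives $\widetilde\Xi_s\circ\Psi=\Psi\circ\Xi_s$, that is, $\Psi^*\Xt=X$.
\end{proof}

\end{document}
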